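# Instantons On Taub-NUT Spaces For Any Gauge Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brane constructions describe instantons on multi-centered Taub-NUT spaces when the gauge group is classical, and are known to be complete for unitary groups when the monodromy at infinity is generic. Here we allow any compact connected gauge group and any monodromy. We show that every instanton of finite action approaches an abelian one at a polynomial rate, and that framed instantons correspond bijectively to holomorphic data in which the metric does not appear. This extends the comparison between Taub-NUT and ALE instantons to all gauge groups. For a group with one simple factor, it also determines exactly which charges occur.

## 1 Introduction

Instantons on ALE hyper-Kahler four-manifolds have two standard descriptions. One is by linear algebra [1]. It is the description that D-branes supply, and it needs a classical gauge group. The other is by holomorphic bundles trivialized at infinity [2,3], and works for any gauge group.

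For the multi-centered Taub-NUT spaces $\mathrm{TN}_k$, it is mainly the first description that has been developed. Cherkis [4] derived a construction by "bows" from branes. Witten [5] found how the monodromy and Chern classes of the resulting $U(N)$ instanton depend on the brane configuration. For the configurations called canonical in [5], these papers showed that, in one complex structure, the moduli space and the instanton bundles agree with those of the ALE space.

It was later proved that bows give all $U(N)$ instantons whose monodromy at infinity has distinct eigenvalues [6]. Under the same assumption, Cherkis and Hurtubise [7] attached to an instanton a holomorphic bundle with flags on a compactification. They matched such bundles with bow data for the classical groups, and left the direct passage from a bundle back to an instanton as a conjecture. For arbitrary monodromy, Cherkis and Stern [8] recently proved that the curvature decays quadratically and that the connection is asymptotically abelian up to an error $o(1/r)$. They ask whether this weak error bound reflects new phenomena.

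In section 2, we establish the holomorphic description, in both directions, for every compact connected group $G$ and every monodromy. With Appendix A, this covers all instantons of finite action, and improves the error in [8] to $O(r^{-1-\delta})$ for every $\delta<1$.

Section 3 draws two consequences. First, the instanton bundles are independent of the radius of the circle, and depend on the monodromy only through an explicit finite set of walls. When that set is empty, they are the instanton bundles of the ALE space. Second, we find a necessary and sufficient condition for an instanton with given charges to exist. The closest earlier results of this second kind are the criterion of [9] for a bow variety [10] to be nonempty, and the construction in [11] of instantons on $\mathbb R^3\times S^1$ with generic monodromy from the constituent monopoles of [12].

Our strategy follows the work of Jarvis on monopoles [13] and the holomorphic picture of calorons in [14]. The normalization of the holomorphic data is a loop group version of the one used for affine Grassmannian slices in [15]. The correspondences that we prove are bijections of sets that preserve the holomorphic bundle. We do not treat the symplectic form or the metric of the moduli space.

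## 2 Holomorphic Description Of Instantons

### 2.1 The Complex Surface

Fix distinct points $x_1,\dots,x_k\in\mathbb R^3$, with $k\ge1$, and put $r=|x|$, $r_\sigma=|x-x_\sigma|$. Let $X$ be the four-manifold with metric
$$ds^2=V\,dx\cdot dx+V^{-1}\theta^2,\qquad V=\ell+\sum_\sigma\frac1{2r_\sigma},\qquad d\theta=\star dV,\tag{2.1}$$
where the circle has period $2\pi$. This is $\mathrm{TN}_k$ for $\ell>0$ and the ALE space for $\ell=0$. We treat the two cases together.

Write $x=(t,\zeta)\in\mathbb R\times\mathbb C$, and use the complex structure in which $d\zeta$ and $V\,dt+i\theta$ have type $(1,0)$. There are holomorphic functions $u,v$ with
$$|u|^2=e^{2\ell t}\prod_\sigma(r_\sigma+t-t_\sigma),\qquad uv=P(\zeta):=\prod_\sigma(\zeta-\zeta_\sigma).\tag{2.2}$$
They identify $X$ with the minimal resolution of the surface $uv=P(\zeta)$, which does not depend on $\ell$ (see for example [7]). The pair $(\zeta,u)$ identifies $\{u\ne0\}$ with $\mathbb C\times\mathbb C^*$. For any $M$, the regions $|u|>M$, $|v|>M$ and $|\zeta|>M$ cover the complement of a compact set. Arguments about $u$ have counterparts about $v$, with $t$ reversed, which we usually leave unstated.

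With $y=\log u$, we have
$$V\,ds^2=|dy-\beta\,d\zeta|^2+V^2|d\zeta|^2,\qquad \beta=\sum_\sigma\frac{r_\sigma-t+t_\sigma}{2r_\sigma(\zeta-\zeta_\sigma)}.\tag{2.3}$$
So $\partial_y$ and $\partial_\zeta$ have bounded length in the metric $V\,ds^2$ wherever $|\zeta|$ or $|u|$ is large.

The natural length scale near infinity is $\rho=rV^{1/2}$. Take a ball of radius $r_0/100$ around a distant point $x_0$, unwrap the circle over it, and divide the metric by $\rho(x_0)^2$. The result again has the form (2.1), in the variable $x/r_0$ and with potential $V/V(x_0)$. These charts therefore have uniformly bounded geometry. We say that a tensor is $\hat O(r^{-\gamma})$ if it and each of its covariant derivatives is $O(r^{-\gamma})$ in these charts.

### 2.2 Behavior At Infinity

Embed $G$ in $U(N)$ so that a maximal torus $T$ is diagonal. Let $\mathfrak t$ be the space of hermitian matrices with $T=\exp(i\mathfrak t)$, and let $\Lambda=\{m\in\mathfrak t:e^{2\pi im}=1\}$. We write $\mathfrak g_{\mathbb C}=\bigoplus_\alpha\mathfrak g_\alpha$, where $\alpha$ is a root or zero. Since $G_{\mathbb C}$ is reductive, it is the stabilizer in $GL(N,\mathbb C)$ of a finite set of tensors.

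A *frame* means a local trivialization of a $G_{\mathbb C}$-bundle. A *metric* means a reduction to $G$, regarded as a hermitian metric on the rank $N$ bundle. In a frame with Gram matrix $h$, the norm of a matrix $\xi$ is $|\xi|=\|h^{1/2}\xi h^{-1/2}\|$.

Choose $\mu\in\mathfrak t$ and $m\in\Lambda$, and set $q=m-k\mu$. If $\ell=0$, we require $q=0$. The model bundle near infinity has two holomorphic frames. The frame $e_+$ is defined outside a fixed wide tube around the negative $t$ axis, and $e_-$ outside such a tube around the positive axis. They are related by
$$e_+=e_-c,\qquad c=\zeta^m(P/\zeta^k)^\mu,\tag{2.4}$$
and their Gram matrices are
$$h_+=|u|^{2\mu}(r+t)^q,\qquad h_-=|v|^{-2\mu}(r-t)^{-q}.\tag{2.5}$$
These are compatible, since $h_+h_-^{-1}=|P|^{2\mu}|\zeta|^{2q}=|c|^2$. The functions $\log h_\pm$ are harmonic, so the Chern connection $A_0$ is anti-selfdual. Its component along the circle is $i(\mu+q/2rV)$, and its monodromy at infinity is $e^{-2\pi i\mu}$. For $U(N)$, up to sign conventions, the entries of $\mu$ and $m$ are the D5-brane positions and linking numbers of [5].

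A *framed instanton* of type $(\mu,m)$ is a smooth anti-selfdual $G$-connection $A$ on $X$, together with an identification of its bundle with the model near infinity, such that
$$|A-A_0|\le C\rho^{-1}r^{-\delta}\quad\text{for some }\delta>0.\tag{2.6}$$
Two framed instantons are equivalent if there is an isomorphism between them that tends to 1 at infinity. We write $\mathcal M_\ell(\mu,m)$ for the set of equivalence classes, with all instanton numbers included. For $\ell=0$, this is the usual framed moduli space of the ALE space. For $\ell>0$, condition (2.6) loses nothing.

**Theorem 1.** *If $\ell>0$, every anti-selfdual $G$-connection of finite action has a framing of some type $(\mu,m)$. The framing can be chosen so that (2.6) holds for every $\delta<1$.*

The first sentence is proved in Appendix A. The second then follows from section 2.6.

### 2.3 The Holomorphic Data

For $\nu\in\mathfrak t$, let $\mathcal P_+(\nu)$ be the group of holomorphic $G_{\mathbb C}$-valued functions $p$, defined for large $|\zeta|$ and $|u|$, such that
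$$\big\||u|^{\nu}p\,|u|^{-\nu}-1\big\|\le C/|\zeta|.\tag{2.7}$$
Equivalently, $p$ is the exponential of a convergent series
$$\sum_\alpha\ \sum_{i\ge1}\ \sum_{j\ge\alpha(\nu)}\zeta^{-i}u^{-j}\xi_{\alpha ij},\qquad \xi_{\alpha ij}\in\mathfrak g_\alpha.\tag{2.8}$$
Define $\mathcal P_-(\nu)$ by replacing $(u,\nu)$ with $(v,-\nu)$.

Consider triples $(E,s_+,s_-)$, where $E$ is a holomorphic $G_{\mathbb C}$-bundle on $X$, and $s_+$, $s_-$ are holomorphic frames on $\{|u|>M\}$ and $\{|v|>M\}$, for some $M$. We require that there exist a holomorphic frame $s$ on $\{|\zeta|>M\}$ with
$$s_+=s\,p_+,\qquad s_-=s\,\zeta^{-m}p_-,\qquad p_\pm\in\mathcal P_\pm(\nu).\tag{2.9}$$
The frame $s$ is not part of the data, and $M$ may be increased freely. Let $\mathcal H(\nu,m)$ be the set of isomorphism classes of such triples. Since $(P/\zeta^k)^\mu\in\mathcal P_-(\nu)$, we may replace $\zeta^{-m}$ by $c^{-1}$ in (2.9), and we do so in the rest of section 2.

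The relevant value of $\nu$ describes the monodromy at a large but finite distance:
$$\nu=\mu+\epsilon q.\tag{2.10}$$
Here $\epsilon>0$ is so small that, for $0<\epsilon'\le\epsilon$, no difference of diagonal entries of $\mu+\epsilon'q$ is an integer unless it is independent of $\epsilon'$.

**Theorem 2.** *There is a bijection $\mathcal M_\ell(\mu,m)\to\mathcal H(\nu,m)$ under which $E$ is the holomorphic bundle defined by the instanton.*

We call $|u|^{2\nu}$ and $|u|^{2\mu}(\log|u|)^q$ the *reduced weights*. The norms they define have the same bounded monomials, so either may be used in (2.7). The second is uniformly comparable to $h_+$ far out on the cone $t>|\zeta|$. Indeed, $r+t$ is comparable to $\log|u|$ there if $\ell>0$, while $q=0$ if $\ell=0$.

### 2.4 From An Instanton To A Triple

#### 2.4.1 The Frame At Large $\zeta$

Fix a large $R$. For $|\zeta|>R$, the fibers of $\zeta$ are cylinders with coordinate $y$. We work in the frame $e_+$, with norms defined by $h_+$.

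If $w$ is a tensor of weight $\gamma$, the monomial $u^{-j}w$ has norm proportional to $|u|^{\gamma(\mu)-j}(r+t)^{\gamma(q)/2}$. Call it *neutral* if both exponents vanish. Otherwise it is unbounded at one end of the cylinder. Fourier expansion therefore gives a Liouville principle:

**(L)** *A holomorphic tensor of bounded norm on a cylinder is a sum of neutral monomials. In particular, its norm is constant.*

Write $\bar\partial_A=\bar\partial+a_1d\bar y+a_2d\bar\zeta$. By (2.3) and (2.6), $|a_i|\le C\kappa$, where $\kappa=r^{-1-\delta}/V$. On each cylinder, $\kappa$ tends to zero at both ends. Since $d\,\mathrm{Re}\,y=V\,dt$ there,
$$\sup\kappa+\int\kappa\,d^2y\le C|\zeta|^{-\delta}.\tag{2.11}$$

We invert $\partial_{\bar y}$ one matrix entry at a time. With $j=\lfloor\nu_a-\nu_b\rfloor$, set
$$(\mathcal K\xi)_{ab}(y)=\frac1\pi\int\frac{e^{-j(y-y')}}{e^{y-y'}-1}\,\xi_{ab}(y')\,d^2y'.\tag{2.12}$$
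Let $\omega$ be the norm of the elementary matrix in position $ab$. Its logarithmic derivative with respect to $\mathrm{Re}\,y$ is $\mu_a-\mu_b+(q_a-q_b)/2rV$, which lies in $[j,j+1)$ if $R$ is large. So $|u|^{-j}\omega$ is nondecreasing, while $|u|^{-j-1}\omega$ decreases, and by (2.5) tends to zero.

It follows that the kernel in (2.12), multiplied by $\omega(y)/\omega(y')$, is bounded by $C(1+1/\mathrm{dist}(y,y'))$ and tends to zero as $\mathrm{Re}\,y\to+\infty$. Hence
$$\sup|\mathcal K\xi|\le C\Big(\sup|\xi|+\int|\xi|\,d^2y\Big).\tag{2.13}$$
Moreover, if $|\xi|\le C\kappa$, dominated convergence shows that $|\mathcal K\xi|\to0$ as $t\to+\infty$, locally uniformly in $\zeta$.

By (2.11) and (2.13), we can solve $g=1-\mathcal K(a_1g)$ by iteration. The solution obeys $(\partial_{\bar y}+a_1)g=0$ and
$$|g-1|\le C|\zeta|^{-\delta},\qquad |g-1|\to0\ \text{ as }t\to+\infty.\tag{2.14}$$
If $w$ is a $G_{\mathbb C}$-invariant tensor, then $g^{-1}w-w$ is holomorphic on each cylinder, bounded, and vanishes at one end. It is zero by (L). So $g$ takes values in $G_{\mathbb C}$.

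We claim that also $(\partial_{\bar\zeta}+a_2)g=0$. Let $\chi_n=\chi(\mathrm{Re}\,y/n)$, where $\chi$ has compact support and equals 1 near 0. Define $g_n$ like $g$, with $\chi_na_1$ in place of $a_1$. Then $g_n$ is smooth in all variables, and $g_n\to g$ by (2.13). Put $\psi_n=(\partial_{\bar\zeta}+\chi_na_2)g_n$. Since $\bar\partial_A^2=0$,
$$(\partial_{\bar y}+\chi_na_1)\psi_n=f_ng_n,\qquad f_n=(\partial_{\bar y}\chi_n)a_2+(\chi_n^2-\chi_n)[a_1,a_2].$$
The operator $\mathcal K$ is independent of $\zeta$, so $\partial_{\bar\zeta}g_n$ is $\mathcal K$ applied to a function of compact support. Thus $\psi_n$ is bounded and vanishes at $t=+\infty$. By (L),
$$\psi_n=\mathcal K(f_ng_n-\chi_na_1\psi_n).$$
Now $|f_n|\le C\kappa$, and the support of $f_n$ recedes to infinity. So (2.13) gives $\psi_n\to0$, locally uniformly in $\zeta$, which proves the claim.

Thus $s=e_+g$ is a holomorphic frame. Normalizing at $t=-\infty$ instead, we get another holomorphic frame $e_-g'=s\,c^{-1}\eta$. Here $|\eta-1|\le C|\zeta|^{-\delta}$ in the norm $h_-$. By (L), $\eta-1$ is a sum of neutral monomials, whose coefficients are holomorphic in $\zeta$ and vanish at infinity. Therefore $\eta\in\mathcal P_-(\nu)$.

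#### 2.4.2 The Frames At Large $u$ And $v$

The next step will be used again in section 3, so we state it separately.

**Lemma.** *Let $\tilde s$ be a smooth frame of a holomorphic bundle on $\{|u|>M\}$ that is holomorphic for $|\zeta|>R'$. Let $b$ be the $d\bar\zeta$ component of the $\bar\partial$ operator in this frame, in coordinates $(\zeta,u)$. Suppose that $\sup_\zeta|b|\to0$ as $u\to\infty$, for one of the reduced weights. Then for large $|u|$ there is a holomorphic frame $\tilde s\,p$ with $\sup_\zeta(1+|\zeta|)|p-1|\to0$ as $u\to\infty$.*

To prove this, solve by iteration, at fixed $u$, the equation
$$p(\zeta)=1-\frac1\pi\int\frac{(bp)(\zeta')}{\zeta-\zeta'}\,d^2\zeta'.$$
This gives the estimate, since $b$ is supported in $|\zeta|\le R'$ and the weight is independent of $\zeta$. For an invariant tensor $w$, the function $p^{-1}w-w$ is entire in $\zeta$ and vanishes at infinity. So $p$ takes values in $G_{\mathbb C}$. In the frame $\tilde s\,p$, the $d\bar\zeta$ component of $\bar\partial$ vanishes. By integrability, the $d\bar u$ component is then entire in $\zeta$. For large $\zeta$ it equals $p^{-1}\partial_{\bar u}p$, which tends to zero. So it vanishes too, and the lemma is proved.

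Apply the lemma to $\tilde s=e_+\exp(\chi\log g)$, where now $\chi(\zeta)$ is 0 for $|\zeta|\le2R$ and 1 for $|\zeta|\ge3R$. The hypothesis follows from (2.14), from $\partial_{\bar\zeta}g=-a_2g$, and from $|a_2|\le C\kappa$. We obtain $s_+\in s\,\mathcal P_+(\nu)$. Starting from $e_-g'$, we likewise obtain $s_-\in s\,c^{-1}\mathcal P_-(\nu)$. So $(E,s_+,s_-)$ belongs to $\mathcal H(\nu,m)$. By construction,
$$|e_\pm^{-1}s_\pm-1|\to0\quad\text{as }t\to\pm\infty,\ \text{uniformly for bounded }\zeta.\tag{2.15}$$

The triple depends only on the equivalence class of the instanton. To see this, call a holomorphic frame $s$ at large $\zeta$ *good* if $|e_+^{-1}s-1|\to0$ as $\zeta\to\infty$, uniformly along the cylinders. Equivalent instantons have the same good frames. By (L), the ratio of two good frames consists of neutral monomials, so it tends to 1 as $\zeta\to\infty$ at fixed $u$. By Liouville's theorem, $s_+$ is therefore the unique holomorphic frame with $s^{-1}s_+\to1$ in that limit, for any good $s$. The frame $s_-$ is characterized in the same way by $s\,c^{-1}$, at fixed $v$.

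### 2.5 Uniqueness

Suppose that $\Theta$ is an isomorphism between the triples of two instantons, with good frames $s$ and $s'$. Write $\Theta(s)=s'\eta$. By (2.9), $\eta\in\mathcal P_+(\nu)$ and $c\eta c^{-1}\in\mathcal P_-(\nu)$. So $\eta$ is bounded on each cylinder. By (L) it consists of neutral monomials, and then (2.7) gives $|\eta-1|\le C/|\zeta|$ on the whole cylinder.

Thus $\Theta$, read in the two framings, tends to 1 as $\zeta\to\infty$, uniformly along the cylinders. By (2.15), it also tends to 1 as $t\to\pm\infty$ with $\zeta$ bounded. So it tends to 1 at infinity.

A holomorphic section of an anti-selfdual bundle has subharmonic squared norm. Hence $\mathrm{tr}\,\Theta^*\Theta+\mathrm{tr}\,(\Theta^*\Theta)^{-1}$ is subharmonic. It is at least $2N$ and tends to $2N$, so it equals $2N$. Then $\Theta$ is unitary as well as holomorphic, and the two framed instantons are equivalent.

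### 2.6 Existence

Let a triple be given, with $s$ as in (2.9). Write $\hat F_H$ for the contraction of the curvature of a metric $H$ with the Kahler form. We must solve $\hat F_H=0$ with the right behavior at infinity.

We first identify $E$ smoothly with the model for large $r$. On $t\ge-2|\zeta|$, take
$$e_+=s\exp\big(\chi(t/|\zeta|)\log p_+\big),\tag{2.16}$$
where $\chi$ is 0 below 2 and 1 above 3. This means $e_+=s_+$ on the whole cone $t\ge3|\zeta|$. Define $e_-$ on $t\le2|\zeta|$ in the same way, from $s\,c^{-1}$ and $p_-$. Then (2.4) holds on the overlap. Let $H_0$ be the metric (2.5), extended over the rest of $X$ so as to be flat near the points $x_\sigma$.

The two holomorphic structures differ only where $2|\zeta|\le|t|\le3|\zeta|$. On slightly wider cones, $\log p_\pm$ is a holomorphic section of the adjoint bundle of the model, with norm $O(1/r)$. By elliptic regularity it is $\hat O(1/r)$. So the Chern connection of $H_0$ is $A_0+\hat O(1/r)$, and on all of $X$
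$$|\hat F_{H_0}|\le CV^{-1}(1+r)^{-3}.\tag{2.17}$$
On functions of $x$, the Laplacian of $X$ is $V^{-1}$ times that of $\mathbb R^3$. For $0<\gamma<1$, the function $w=(1+r^2)^{-\gamma/2}$ therefore satisfies
$$-\Delta w\ge\gamma(1-\gamma)V^{-1}(1+r^2)^{-1-\gamma/2}\ge C^{-1}|\hat F_{H_0}|.\tag{2.18}$$

We use three published results.

(a) On a compact Kahler manifold with nonempty boundary, a holomorphic vector bundle has a metric with $\hat F_H=0$ and any prescribed boundary values. It is the limit of the heat flow [16].

(b) If $\hat F_H=0$, then $\Delta\log\mathrm{tr}(H_0^{-1}H)\ge-C|\hat F_{H_0}|$, with the operator norm and a universal constant. The same holds for $\mathrm{tr}(H^{-1}H_0)$ [17].

(c) On a ball of bounded geometry, suppose that the curvature of $H_0$ and all its derivatives are bounded, that $\hat F_H=0$, and that $\log(H_0^{-1}H)$ is bounded. Then each derivative of $\log(H_0^{-1}H)$ is bounded on a smaller ball, in terms of these bounds [18].

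Let $H_n$ be the solution given by (a) on $\{r\le n\}$, with boundary value $H_0$. The velocity of the flow lies in the adjoint bundle, so $H_n$, like the initial value $H_0$, is a reduction to $G$.

Apply (b), (2.18) and the maximum principle to the $j$th symmetric power of the vector bundle. If $\lambda$ is an eigenvalue of $H_0^{-1}H_n$, we get
$$j\,|\log\lambda|\le\log\dim\mathrm{Sym}^j\mathbb C^N+jCw.$$
Letting $j\to\infty$ gives $|\log(H_0^{-1}H_n)|\le Cw$, uniformly in $n$. By (c), a subsequence converges smoothly to a metric $H$ on $X$ with $\hat F_H=0$ and the same bound.

Now apply (c) in the rescaled charts of section 2.1, and interpolate between the derivative bounds and the bound $Cw$. This gives $\log(H_0^{-1}H)=\hat O(r^{-\delta})$ for every $\delta<1$. Composing (2.16) with $(H_0^{-1}H)^{-1/2}$, we obtain a framing in which the Chern connection of $H$ obeys
$$A-A_0=\hat O(r^{-\delta})\qquad\text{for every }\delta<1.\tag{2.19}$$

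On the cones $\pm t\ge2|\zeta|$ we have $|p_\pm-1|\le C/|\zeta|$, so $s$ is a good frame for this instanton. By the characterization at the end of section 2.4, its triple is the given one. This proves Theorem 2, and shows that every class has a representative obeying (2.19).

## 3 The ALE Limit And The Allowed Charges

### 3.1 Overview

The set $\mathcal H(\nu,m)$ depends on $X$ only as a complex surface, so Theorem 2 already shows that the instanton bundles do not depend on $\ell>0$. It depends on $\nu$ only through the position of $\nu$ relative to the *walls* $\alpha(x)=j$ in $\mathfrak t$, with $\alpha$ a root and $j\in\mathbb Z$. In section 3.2, we show that certain walls have no effect, which gives the comparison with the ALE space. In section 3.3, we use the triples to find all topological types of instantons.

### 3.2 Dependence On The Monodromy

Let $\Sigma(\mu,m)$ be the finite set of walls that strictly separate $\mu$ from $m/k$.

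**Theorem 3.** *If $\Sigma(\mu,m)=\Sigma(\mu',m)$, there is a canonical bijection $\mathcal M_\ell(\mu,m)\cong\mathcal M_{\ell'}(\mu',m)$ that preserves the holomorphic bundle. In particular, if $\Sigma(\mu,m)$ is empty, then*
$$\mathcal M_\ell(\mu,m)\cong\mathcal M_0(m/k,m),\tag{3.1}$$
*the space of framed ALE instantons with monodromy $e^{-2\pi im/k}$.*

In a canonical configuration of [5], the D5-brane positions and linking numbers are ordered in the same way, with the linking numbers between 1 and $k$. Then $\mu$ and $m/k$ lie in one closed alcove and $\Sigma$ is empty, so (3.1) applies. For $k=1$, $m=0$ and any $\mu$ in the closed fundamental alcove, (3.1) matches $G$-instantons on Taub-NUT space with $G$-instantons on $\mathbb R^4$. This includes the exceptional groups.

To prove the theorem, note that $\nu$ is obtained by moving $\mu$ slightly toward $m/k$. So $\nu$ lies on no wall that misses $m/k$, and $\Sigma(\mu,m)$ specifies its chamber with respect to those walls. Chambers are connected. It is therefore enough to show that
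$$\mathcal H(\nu,m)=\mathcal H(\nu',m)\tag{3.2}$$
when every wall through $\nu'$ contains $m/k$, and $\nu$ is any point sufficiently close to $\nu'$.

By (2.8), $\mathcal P_\pm(\nu)\subset\mathcal P_\pm(\nu')$, which gives one inclusion. For the other, take a triple in $\mathcal H(\nu',m)$. Write $s_+=sp_+$ and $s_-=sc^{-1}p_-$, now with $c=\zeta^m(P/\zeta^k)^{\nu'}$. Let $\mathfrak z$ be the sum of the $\mathfrak g_\alpha$ with $\alpha(\nu')\in\mathbb Z$. For these $\alpha$, our assumption says that $\alpha(m)=k\alpha(\nu')$. The limits
$$z_+(\zeta)=\lim_{u\to\infty}u^{\nu'}p_+u^{-\nu'},\qquad z_-(\zeta)=\lim_{v\to\infty}v^{-\nu'}p_-v^{\nu'}$$
take values in $\exp\mathfrak z$, are holomorphic near $\zeta=\infty$, and equal 1 there.

Let $\mathfrak z_\pm\subset\mathfrak z$ be the sum of those $\mathfrak g_\alpha$ with $\pm\alpha(\nu-\nu')\le0$. By (2.8), $p_\pm\in\mathcal P_\pm(\nu)$ exactly when $\log z_\pm\in\mathfrak z_\pm$. Since $\mathfrak z_++\mathfrak z_-=\mathfrak z$, the implicit function theorem gives a holomorphic factorization near $\zeta=\infty$,
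$$z_+^{-1}z_-=b_+^{-1}b_-,\qquad \log b_\pm\in\mathfrak z_\pm,\qquad b_\pm(\infty)=1.$$
Put $z=z_+b_+^{-1}=z_-b_-^{-1}$ and $\eta=u^{-\nu'}zu^{\nu'}$. Then $\eta$ is single-valued and holomorphic on the cylinders at large $\zeta$. The relation $\alpha(m)=k\alpha(\nu')$ gives $c\eta c^{-1}=v^{\nu'}zv^{-\nu'}$. Replacing $s$ by $s\eta$ thus replaces $z_\pm$ by $b_\pm$. This proves (3.2).

### 3.3 Which Charges Occur

#### 3.3.1 The Criterion

Assume now that $[\mathfrak g,\mathfrak g]$ is simple, as for $U(N)$ with $N\ge2$ or for any simple group. Let $\alpha_i$, $i\ge1$, be the simple roots, and let $\alpha_0$ be the lowest root. Choose an invariant inner product with $|\alpha_0^\vee|^2=2$, and define the action by $S=\frac1{8\pi^2}\int|F|^2$. The closed fundamental alcove $\mathfrak A$ is the set on which all the functions
$$\hat\alpha_i(x)=\langle\alpha_i^\vee,x\rangle+\delta_{i0}$$
are nonnegative.

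For $\gamma\in\Lambda$, the change of frames $e_+\to e_+u^\gamma$, $e_-\to e_-v^{-\gamma}$ replaces $(\mu,m)$ by $(\mu+\gamma,m+k\gamma)$. Using this and the Weyl group, we may assume that $\nu\in\mathfrak A$. Then also $\mu\in\mathfrak A$.

Choose the $t$ axis so that the $\zeta_\sigma$ are distinct. Over the upward ray from $x_\sigma$ lies a cigar $C_\sigma$, with coordinate $u$. Comparing $e_+$ on a large circle with a frame that extends over $C_\sigma$, we get an element of $\pi_1(G)$. For $U(N)$, these are the first Chern numbers that [5] identifies with NS5-brane linking numbers. The group $\pi_1(G)$ is the quotient of $\Lambda$ by the coroot lattice, and each class has a unique representative in $\Lambda\cap\mathfrak A$. We call these representatives $\lambda_\sigma$.

**Theorem 4.** *Let $\nu\in\mathfrak A$. A framed instanton of type $(\mu,m)$, with classes $\lambda_1,\dots,\lambda_k$ and action $S$, exists if and only if there are nonnegative integers $n_i$, $i\ge0$, such that*
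$$m=\sum_\sigma\lambda_\sigma-\sum_in_i\alpha_i^\vee,\qquad S=\frac12\sum_\sigma|\mu-\lambda_\sigma|^2+\sum_in_i\,\hat\alpha_i(\mu).\tag{3.3}$$

By Theorem 1, this accounts for all instantons of finite action on $\mathrm{TN}_k$. For example, if $G$ is simply connected and the monodromy is trivial, then $\mu=\lambda_\sigma=0$ and $S=n_0$ is an integer. For $SU(2)$, integrality was shown in [19] under an extra decay hypothesis.

As a check, take $SU(2)$ on the Eguchi-Hanson space, with monodromy $-1$. Then $k=2$, $m=\alpha_1^\vee$ and $\mu=m/2$, and (3.3) gives the familiar values $S=\frac12+n_1$.

#### 3.3.2 The Action

By (3.2), in statements about triples we may take $\nu$ in the interior of $\mathfrak A$. Compactify $X$ to the blowup $\hat X$ of $\mathbb P^1_\zeta\times\mathbb P^1_u$ at the points $(\zeta_\sigma,0)$. We have added sections $D_+$ at $u=\infty$ and $D_-$ at $v=\infty$, and a fiber $D_\infty$ at $\zeta=\infty$. The fiber over $\zeta_\sigma$ has two components $C_\sigma^\pm$, which meet $D_\pm$ respectively and have self-intersection $-1$. The curve $C_\sigma^+$ is the closure of $C_\sigma$.

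Since $|\alpha(\nu)|<1$, the functions $p_\pm$ extend holomorphically across $D_\pm$, where they take values in opposite Borel subgroups. So the frames $s_+,s_-,s$ extend $E$ to a bundle $\hat E$ on $\hat X$, with Borel reductions along $D_\pm$. By (2.9), the associated $T_{\mathbb C}$-bundles have degree 0 on $D_+$ and $m$ on $D_-$. Let $d$ be the instanton number of $\hat E$, normalized like $S$. For $U(N)$ with the trace form, $d=-\mathrm{ch}_2(\hat E)$.

We claim that
$$S=d-\langle\mu,m\rangle+\tfrac k2|\mu|^2.\tag{3.4}$$
By deforming the cutoff, the identification (2.16) is homotopic to one whose cutoff depends only on $|\zeta|$ on each half of the end. That identification extends over $D_+\cup D_\infty\cup D_-$. So $\hat E$ is obtained topologically by using the framing to attach a fixed extension of the model. For two instantons of the same type, the difference of the values of $d$ is therefore their relative instanton number. This equals the difference of the actions, because the Chern-Simons boundary term tends to zero by (2.19). Hence it suffices to check (3.4) in one example of each type.

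For any $\lambda_\sigma\in\Lambda$ with sum $m$, there is an abelian triple with $s=s_+=s_-\prod_\sigma(\zeta-\zeta_\sigma)^{\lambda_\sigma}$, in which $s_+u^{-\lambda_\sigma}$ is a frame near $x_\sigma$. Its instanton has Gram matrix $e^{2\ell\mu t}\prod_\sigma(r_\sigma+t-t_\sigma)^{\lambda_\sigma}$ in the frame $s_+$. Its first Chern class is $\sum_\sigma\lambda_\sigma[C_\sigma^-]$, so $d=\frac12\sum_\sigma|\lambda_\sigma|^2$. With $\Phi=\ell\mu+\sum_\sigma\lambda_\sigma/2r_\sigma$, its action is
$$S=\frac1{2\pi}\int V\big|\nabla(\Phi/V)\big|^2d^3x=\frac1{4\pi}\int\nabla^2\big(|\Phi|^2/V\big)\,d^3x=\frac12\sum_\sigma|\mu-\lambda_\sigma|^2,$$
where the integrals exclude the points $x_\sigma$. This agrees with the computation for line bundles in [5], and proves (3.4).

Return to a general instanton, with classes $\lambda_\sigma\in\mathfrak A$. Let $\hat E^0$ be the abelian bundle with these charges, and put $m^0=\sum_\sigma\lambda_\sigma$. The bundles $\hat E$ and $\hat E^0$ have the same $\pi_1(G)$-valued degree on $D_+$, $D_\infty$ and the $C_\sigma^+$, which generate $H_2(\hat X,\mathbb Z)$. Evaluating the degree on $D_-$, we see that $m-m^0$ is in the coroot lattice.

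Moreover, $\hat X$ minus a point is homotopy equivalent to a wedge of two-spheres. So the two bundles are topologically isomorphic away from a point, and $n_0=d-d^0$ is an integer. The first equation in (3.3) now defines integers $n_i$ for $i\ge1$, and the second is (3.4). It remains to show that the values of the $n_i$ that occur are exactly the nonnegative ones.

#### 3.3.3 Positivity

We use direct images under the map $\pi:\hat X\to\mathbb P^1_\zeta$. For $U(N)$, such direct images of the defining bundle were studied in [7]. Here we work with the adjoint bundle.

Let $x$ be a vertex of $\mathfrak A$, meaning a point at which all but one of the $\hat\alpha_i$ vanish. Put $j_\alpha=\lceil\alpha(x)\rceil$. Let $W$ be the locally free sheaf of sections of $\mathrm{ad}\,\hat E$, meromorphic along $D_\pm$, whose $\mathfrak g_\alpha$ component vanishes to order at least $j_\alpha$ along $D_+$ and at least $1-j_\alpha$ along $D_-$. Components may be taken in the frames $s_\pm$ or $s$, since by (2.8) the functions $p_\pm$ preserve these conditions.

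On the fibers near $\zeta=\infty$, $W$ is a sum of copies of $\mathcal O(-1)$. So $\pi_*W=0$, and $R^1\pi_*W$ has finite length $L=-\chi(W)$. Define $W^0$ and $L^0$ from $\hat E^0$ in the same way.

By Riemann-Roch, $\chi(\mathrm{ad}\,\hat E)-\chi(\mathrm{ad}\,\hat E^0)=-2h^\vee n_0$, where $h^\vee$ is the dual Coxeter number. Passing to $W$ removes, for each $\alpha$, a signed number $1-j_\alpha$ of line bundles on $D_-$. Each has degree $\alpha(m)$ plus a constant that is the same for the two bundles. The contributions from $D_+$ are also the same for the two bundles. Since $\sum_\alpha\alpha=0$,
$$L-L^0=2h^\vee n_0-\sum_\alpha j_\alpha\,\alpha(m-m^0).$$
The vector $\sum_\alpha(j_\alpha-\alpha(x))\alpha$ is invariant under reflection in each root that is integral at $x$. At a vertex these roots span the root space, so the vector vanishes. Using $\sum_\alpha\alpha(x)\alpha(m-m^0)=2h^\vee\langle x,m-m^0\rangle$, we find
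$$L-L^0=2h^\vee\sum_in_i\,\hat\alpha_i(x).\tag{3.5}$$
At most one term on the right is nonzero. So we need to prove that $L\ge L^0$ at every vertex.

The sheaf $W^0$ is a sum of line bundles of degree $-1$ on the smooth fibers. On $(C_\sigma^+,C_\sigma^-)$, the summand $\alpha$ has degrees $(e,-1-e)$, where $e=-\lceil\alpha(x-\lambda_\sigma)\rceil$. Both $x$ and $\lambda_\sigma$ lie in $\mathfrak A$, so $e\in\{-1,0,1\}$. For $e=-1$ or $0$, the summand has no cohomology on this fiber. For $e=1$, its twist by $-C_\sigma^-$ has none, and the quotient by this twist is $\mathcal O(-2)$ on $C_\sigma^-$. It then contributes length 1. Thus $L^0=\sum_\sigma N_\sigma$, where $N_\sigma$ counts the roots with $e=1$. Note that $N_\sigma$ is also the dimension of the space of sections of $W^0$ on $C_\sigma^+$ that vanish at the node.

The restriction of $W$ to $C_\sigma^+$ is determined by a $G_{\mathbb C}$-bundle on $\mathbb P^1$ with a Borel reduction at one point. For a fixed degree in $\pi_1(G)$, the stack of $G_{\mathbb C}$-bundles is smooth and connected [20]. So the stack of such pairs is irreducible. The pair coming from $\hat E^0$ is open in it, since its sheaf of infinitesimal automorphisms is a sum of line bundles of degrees $-\lceil\alpha(\nu-\lambda_\sigma)\rceil\ge-1$, and so has no $H^1$.

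By semicontinuity, $W$ has at least $N_\sigma$ independent sections on $C_\sigma^+$ that vanish at the node. They extend by zero over $C_\sigma^-$. The Euler characteristic of $W$ on the fiber is zero, so its $H^1$ on the fiber has dimension at least $N_\sigma$. By base change, $R^1\pi_*W$ has length at least $N_\sigma$ at $\zeta_\sigma$. Hence $L\ge L^0$, and all $n_i$ are nonnegative.

#### 3.3.4 Construction

Conversely, let $\lambda_\sigma\in\Lambda\cap\mathfrak A$ and integers $n_i\ge0$ be given, with $m$ as in (3.3). Start from the abelian triple $(E^0,s_+^0,s_-^0)$. Choose distinct points $z_a\in\mathbb C$, different from the $\zeta_\sigma$, and give $n_i$ of them the label $i$.

Choose root vectors $E_{\pm\alpha_i}$ with $[E_{\alpha_i},E_{-\alpha_i}]=\alpha_i^\vee$, and put
$$Y_i=u^{-\delta_{i0}}E_{-\alpha_i},\qquad Y_i'=u^{\delta_{i0}}E_{\alpha_i}.$$
Since $\nu$ is interior to $\mathfrak A$, $Y_i$ tends to zero in the weight $|u|^{2\nu}$ as $u\to\infty$. Likewise $Y_i'$ tends to zero in the weight $|v|^{-2\nu}$ as $v\to\infty$, for bounded $\zeta$. The two generate a copy of $\mathfrak{sl}_2$. The identity
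$$\begin{pmatrix}1&1/z\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&z\end{pmatrix}=\begin{pmatrix}1/z&0\\0&z\end{pmatrix}\begin{pmatrix}1&0\\1/z&1\end{pmatrix}$$
then gives
$$\exp(Y_i/z)\,\gamma_i(z)=z^{\alpha_i^\vee}\exp(Y_i'/z),\tag{3.6}$$
with $\gamma_i$ holomorphic and invertible at $z=0$.

For a point $z_a$ with label $i=i(a)$, put $z=\zeta-z_a$. Define $E$ by modifying $E^0$ along the fiber $z=0$, declaring $s_+^0\exp(Y_i/z)$ to be a frame there. Let $\chi_a(\zeta)$ be cutoffs with small disjoint supports, equal to 1 near $z_a$. Then
$$\tilde s_+=s_+^0\prod_a\exp\big(\chi_aY_{i(a)}/(\zeta-z_a)\big)$$
is a smooth frame of $E$ on $\{u\neq0\}$.

On the other side, put $Q=\prod_a(\zeta-z_a)^{\alpha^\vee_{i(a)}}$. Near $z_a$ we have $s_-^0Q=s_+^0z^{\alpha_i^\vee}\tau$, with $\tau(\zeta)$ holomorphic and $T_{\mathbb C}$-valued. Define $\tilde s_-$ to be $s_+^0z^{\alpha_i^\vee}\exp(\chi_aY_i'/z)\tau$ there, and $s_-^0Q$ elsewhere. By (3.6), it is a smooth frame of $E$ on $\{v\ne0\}$.

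Both frames satisfy the hypothesis of the lemma in section 2.4.2. The lemma yields a triple obeying (2.9), with $s=s_+^0$, with the required $m$, and with classes $\lambda_\sigma$.

We must still check that its integers, say $n_i'$, are the chosen $n_i$. As the two sets give the same $m$, the function $\sum_i(n_i'-n_i)\hat\alpha_i$ is constant, and we need this constant to vanish. Over the finite $\zeta$ plane, $W$ agrees with $W^0$ away from the points $z_a$. So $L-L^0$ is the sum of the lengths of $R^1\pi_*W$ at these points. Near $z_a$, the sheaf $W$ is determined by $\gamma_{i(a)}$, so the length depends only on the label and the vertex.

By (3.5), it is therefore enough to treat a single point, with label $i$. Take a vertex with $\hat\alpha_i(x)=0$. Then $Y_i$ and $Y_i'$, and hence $\gamma_i$, preserve the conditions defining $W$ at both ends. So $W$ is a sum of copies of $\mathcal O(-1)$ on the modified fiber, and $L=L^0$. By (3.5) the constant is zero. Theorem 2 now supplies the instanton, and Theorem 4 is proved.

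## Appendix A. Finite Action And Framings

Let $\ell>0$, and let $A$ be anti-selfdual with finite action. From [8] we take only one statement: a unitary instanton of finite action on $\mathrm{TN}_k$, with any monodromy, has $|F|\le Cr^{-2}$. By elliptic regularity, $F=\hat O(1)$. We write $O(r^{-\infty})$ for a term that is $\hat O(r^{-n})$ for all $n$. For the terms below, interpolation reduces such a bound to the bound without derivatives.

**Reduction to three dimensions.** Let $K$ generate the circle action, so that $K=\hat O(1/r)$. Let $U$ be the holonomy around the fibers. For an invariant vector field $Y$,
$$U^{-1}\nabla_YU=\int_0^{2\pi}f_Y(\tau)\,d\tau,\tag{A.1}$$
where $f_Y(\tau)$ is $F(K,Y)$ transported back along the fiber. So $\nabla U=\hat O(1/r)$, and the conjugacy class of $U$ converges at the rate $1/r$ to that of some $U_\infty$. Near that class there is a smooth equivariant decomposition $U=U_0e^{-2\pi\phi}$, with $U_0$ conjugate to $U_\infty$ and $\phi\in\mathfrak g$ small and commuting with $U_0$. Both $U_0$ and $\phi$ are parallel along the fibers, and $\phi=\hat O(1/r)$.

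On each fiber, the operator $\mathcal D=\nabla_K-\mathrm{ad}\,\phi$ has holonomy $\mathrm{Ad}\,U_0$, so its spectrum is fixed and discrete. Each application of $\mathcal D$ to $F(K,Y)$ gains a factor $1/r$. Therefore $F(K,Y)$ lies in the kernel of $\mathcal D$ up to $O(r^{-\infty})$. To this accuracy, $f_Y(0)$ commutes with $U_0$ and $f_Y(\tau)=e^{\tau\,\mathrm{ad}\,\phi}f_Y(0)$. By the formula for the derivative of the exponential, (A.1) is then the variation of $U$ produced by $\delta U_0=0$, $\delta\phi=-f_Y(0)$. Hence
$$\nabla U_0=O(r^{-\infty}),\qquad \nabla\phi+\iota_KF=O(r^{-\infty}).\tag{A.2}$$

The section $U_0$ reduces the bundle to the centralizer $Z$ of $U_\infty$. Project $A-\phi\theta$ to a $Z$-connection. The horizontal lift of $K$ generates a flow whose value at time $2\pi$ is the central element $U_\infty$, so we can average the connection over this flow. By (A.2), projecting and averaging change it by $O(r^{-\infty})$. We get a $Z$-connection $B$, with fiber holonomy $U_\infty$, such that
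$$A=B+\phi\,\theta+O(r^{-\infty}),\qquad \iota_KF_B=0.$$
Its adjoint bundle, its curvature and $\phi$ descend to the complement of a ball in $\mathbb R^3$. As in [21], anti-selfduality becomes the Bogomolny equation $F_B=-\star d_B(V\phi)$, here up to $O(r^{-\infty})$.

**Convergence.** Put $\Psi=rV\phi$, use radial gauge, and let a prime denote $r\partial_r$. From now on $d_B$ and $\star$ refer to the unit sphere, and $f=\star F_B$. The fields $\Psi$ and $f$ are bounded with all their derivatives. Up to $O(r^{-\infty})$, the equation reads
$$(\Psi',B')=\xi,\qquad \xi=(\psi,b):=(\Psi-f,\ \star d_B\Psi).$$
This is the gradient flow of the functional $\int_{S^2}\big(\frac12|\Psi|^2-\langle\Psi,f\rangle\big)$, which stays bounded. So $\int\|\xi\|^2dr/r$ is finite, and $\xi\to0$ with all derivatives.

We now use the standard argument for convergence to a nondegenerate critical point. Differentiating gives $\xi'=\mathcal L\xi+O(r^{-\infty})$, where the Hessian
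$$\mathcal L(\psi,b)=\big(\psi-\star d_Bb,\ \star(d_B\psi-[\Psi,b])\big)$$
is symmetric. Also, $\xi$ is orthogonal to the infinitesimal gauge transformations $([\Psi,\chi],d_B\chi)$, that is,
$$d_B^*b-[\Psi,\psi]=0.\tag{A.3}$$

At a critical point, $\Psi$ is parallel and $f=\Psi$. There the kernel of $\mathcal L$ consists of gauge transformations, as we check on two complementary subbundles. On the kernel of $\mathrm{ad}\,\Psi$, which is a flat bundle, the equations $d_B\psi=0$ and $\psi=\star d_Bb$ give $\psi=0$ by integration by parts. Then $b$ is closed, and hence exact. On the orthogonal complement, write $\psi=[\Psi,\chi]$. Then $d_B\psi=[\Psi,b]$ gives $b=d_B\chi$.

So at a critical point, $\mathcal L$ together with the left side of (A.3) is an operator with injective symbol and no kernel. Along any sequence $r\to\infty$, a subsequence of the fields converges, up to gauge, to a critical point. By the elliptic estimate, it follows that $\|\xi\|\le C\|\mathcal L\xi\|$ for large $r$. Since $\mathcal L'$ is of order zero and tends to zero,
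$$(\|\xi\|^2)''=4\|\mathcal L\xi\|^2+2\langle\mathcal L'\xi,\xi\rangle+O(r^{-\infty})\ge4\delta^2\|\xi\|^2-O(r^{-\infty})$$
for some $\delta>0$. As $\|\xi\|$ tends to zero, the maximum principle gives $\|\xi\|=O(r^{-\delta})$. After decreasing $\delta$, interpolation gives the same bound for all derivatives.

Integrating in $r$, we find that $B$ and $\Psi$ converge at the rate $r^{-\delta}$ to limits $B_\infty$ and $iq/2$. Here $q$ is parallel, and the curvature of $B_\infty$ is $iq/2$ times the area form of $S^2$. Since $B-B_\infty$ has no component along the fiber,
$$A=B_\infty+\frac{iq}{2rV}\,\theta+O(r^{-1-\delta}).\tag{A.4}$$

The fiber generates the fundamental group of the end. So the holonomy group of $B_\infty$ is generated by $\exp(i\mathbb Rq)$ and the element $U_\infty$, which commutes with it. As $G$ is connected, these lie in one maximal torus, and we may write $U_\infty=e^{-2\pi i\mu}$ with $\mu,q\in\mathfrak t$. A section of the circle bundle over the punctured sphere bounds $k$ times the fiber, and Stokes' theorem on it gives $m=q+k\mu\in\Lambda$. A $T$-connection on the end is determined by its curvature and its holonomy around one fiber. So the first two terms in (A.4) are the model $A_0$ of type $(\mu,m)$, and (A.4) is the required framing.

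## References

[1] P. B. Kronheimer and H. Nakajima, "Yang-Mills Instantons On ALE Gravitational Instantons," Math. Ann. 288 (1990) 263.

[2] S. K. Donaldson, "Instantons And Geometric Invariant Theory," Commun. Math. Phys. 93 (1984) 453.

[3] S. Bando, "Einstein-Hermitian Metrics On Non-Compact Kähler Manifolds," in *Einstein Metrics And Yang-Mills Connections* (Dekker, 1993).

[4] S. A. Cherkis, "Moduli Spaces Of Instantons On The Taub-NUT Space," arXiv:0805.1245.

[5] E. Witten, "Branes, Instantons, And Taub-NUT Spaces," arXiv:0902.0948.

[6] S. A. Cherkis, A. Larraín-Hubach and M. Stern, "Instantons On Multi-Taub-NUT Spaces," parts I (arXiv:1608.00018), II and III.

[7] S. A. Cherkis and J. Hurtubise, "Instantons And Bows For The Classical Groups," arXiv:2007.04474.

[8] S. A. Cherkis and M. Stern, "The Asymptotic Structure Of Monopoles In $\mathbb R^3$, Calorons, And Instantons On ALF Spaces," arXiv:2510.15834.

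[9] T. Gaibisso, "Supersymmetry For Brane Diagrams And Bow Varieties," arXiv:2504.19226.

[10] H. Nakajima and Y. Takayama, "Cherkis Bow Varieties And Coulomb Branches Of Quiver Gauge Theories Of Affine Type A," arXiv:1606.02002.

[11] L. Foscolo and C. Ross, "Calorons And Constituent Monopoles," arXiv:2207.08705.

[12] K. Lee, "Instantons And Magnetic Monopoles On $\mathbb R^3\times S^1$ With Arbitrary Simple Gauge Groups," Phys. Lett. B426 (1998) 323.

[13] S. Jarvis, "Euclidean Monopoles And Rational Maps" and "Construction Of Euclidean Monopoles," Proc. London Math. Soc. 77 (1998) 170 and 193.

[14] H. Garland and M. K. Murray, "Kac-Moody Monopoles And Periodic Instantons," Commun. Math. Phys. 120 (1988) 335; B. Charbonneau and J. Hurtubise, "Calorons, Nahm's Equations On $S^1$ And Bundles Over $\mathbb P^1\times\mathbb P^1$," Commun. Math. Phys. 280 (2008) 315.

[15] A. Braverman, M. Finkelberg and H. Nakajima, "Coulomb Branches Of 3d $\mathcal N=4$ Quiver Gauge Theories And Slices In The Affine Grassmannian," arXiv:1604.03625.

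[16] S. K. Donaldson, "Boundary Value Problems For Yang-Mills Fields," J. Geom. Phys. 8 (1992) 89.

[17] C. T. Simpson, "Constructing Variations Of Hodge Structure Using Yang-Mills Theory And Applications To Uniformization," J. Amer. Math. Soc. 1 (1988) 867, Lemma 3.1.

[18] S. Bando and Y.-T. Siu, "Stable Sheaves And Einstein-Hermitian Metrics," in *Geometry And Analysis On Complex Manifolds* (World Scientific, 1994), Proposition 1; A. Jacob and T. Walpuski, arXiv:1603.07702, Theorem C.1.

[19] G. Etesi, "On The Energy Spectrum Of Yang-Mills Instantons Over Asymptotically Locally Flat Spaces," arXiv:1103.0241.

[20] N. Hoffmann, "On Moduli Stacks Of G-Bundles Over A Curve," in *Affine Flag Manifolds And Principal Bundles* (Birkhäuser, 2010).

[21] P. B. Kronheimer, "Monopoles And Taub-NUT Metrics," M.Sc. thesis, Oxford (1985).
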